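\documentclass[11pt,a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\SL}{\operatorname{SL}(2,\R)}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{hypothesis}{Hypothesis}

\begin{document}

\title{Critical graphs, discontinuity of Lyapunov exponents over expanding maps, and Viana's single holonomy conjecture}
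\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Viana conjectured that a single invariant holonomy suffices for the continuity of the Lyapunov exponent of $\SL$-cocycles. This would imply continuity for all cocycles over expanding maps. We show that the conjecture fails, even in the $C^r$-topology for any finite $r$. Over expanding circle maps we determine all discontinuity points. They are the cocycles that preserve a line field which attracts strongly enough on average and repels strongly enough along some other invariant measure. The proof uses the mechanism behind riddled and intermingled basins.
\end{abstract}

\section{Introduction}

Over an aperiodic invertible ergodic system, a continuous $\SL$-cocycle is a $C^0$-continuity point of the Lyapunov exponent only if it is uniformly hyperbolic or has exponent zero. This is the theorem of Ma\~n\'e and Bochi \cite{Bochi}. For independent random matrices, on the other hand, the exponents are continuous \cite{BV,AEV}. Backes, Brown and Butler \cite{BBB} extended the two-dimensional result to cocycles over subshifts of finite type that converge together with their stable \emph{and} unstable holonomies, which covers fibre-bunched H\"older cocycles. Discontinuity points in H\"older topologies without fibre bunching were found by Bocker and Viana \cite{BV} and by Butler \cite{Butler}; see also \cite{MS,Saraiva}. The perturbations in \cite{BV,Butler} depend on both the past and the future of the base point.

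Viana and Yang \cite{VY} then discovered that the Ma\~n\'e--Bochi theorem fails over expanding maps. A cocycle over such a map does not depend on the past, so its lift to the natural extension has a trivial stable holonomy. This suggests that one holonomy is enough, and Viana \cite[Conjecture 6.3]{V2} conjectured that it is. We use the formulation in \cite[Section 1]{FM}, where the base is a subshift of finite type with a fully supported ergodic measure with local product structure:
\begin{quote}
If cocycles $B_k$ with stable holonomies $H^{s,k}$ converge uniformly, together with these holonomies, to $(A,H^s)$, then their Lyapunov exponents converge to that of $A$.
\end{quote}
The best result towards the conjecture that we know of is due to Freijo and Marin \cite{FM}. They prove it when the convergence takes place in a H\"older topology and $A$ is non-uniformly fibre-bunched.

Here we disprove the conjecture. For every finite $r$ there is an analytic cocycle over the doubling map that has a positive exponent and is a $C^r$-limit of cocycles whose exponents tend to zero. We also find the statement that replaces the conjecture over expanding circle maps: a necessary and sufficient condition for a $C^r$-cocycle to be a continuity point, for every $r>0$.

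Our starting point is Keller's work on intermingled basins \cite{Keller}. He considers an invariant graph over an expanding map that attracts on average but repels along some invariant measure. The boundary of its basin is a measurable \emph{critical graph}. It comes close to the attractor over those base points where products of fibre derivatives along the attractor become large before they decay. For a projective cocycle, the attractor is the unstable Oseledets direction and the critical graph is the stable one. Their close encounters are the places where a small perturbation can exchange the two directions, and they can be recognized without knowing the past.

The rest of this section fixes the setting. Section~2 contains the three main theorems and the counterexample, and Section~3 contains the proofs.

\subsection{The setting}

\begin{hypothesis}\label{hyp:base}
$S$ is a $C^\infty$ map of $\T=\R/\Z$ with $S'>1$ and $S(0)=0$, and $\mu$ is the invariant Gibbs measure of a H\"older potential on $\T$, for instance the absolutely continuous invariant probability.
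\end{hypothesis}

Let $\cP(S)$ be the set of invariant probability measures, and put $\chi_\nu:=\int\log S'\,d\nu$ for $\nu\in\cP(S)$. The natural extension of $(S,\mu)$ consists of the orbits $\hat\omega=(\omega_j)_{j\in\Z}$ and carries the measure $\hat\mu$. For non-integer $r$, the symbol $C^r$ refers to the usual H\"older space.

\begin{definition}
For $r\in[0,\infty)$ let $\cC^r:=C^r(\T,\SL)$. For $A\in\cC^0$ put $A^n(\omega):=A(S^{n-1}\omega)\cdots A(\omega)$ and
\[
L(A):=\lim_{n\to\infty}\frac1n\int\log\|A^n\|\,d\mu=\inf_{n\ge1}\frac1n\int\log\|A^n\|\,d\mu .
\]
\end{definition}

The function $L$ is non-negative and upper semicontinuous on $\cC^0$. Let $\P$ be the real projective line. Each $A$ defines a skew product
\[
F_A:\T\times\P\to\T\times\P,\qquad F_A(\omega,x)=(S\omega,f_\omega(x)),\quad f_\omega(x):=A(\omega)x .
\]
We write $|A(\omega)x|$ for the length of the image of a unit vector in $x$. In the angle metric, $f_\omega'(x)=|A(\omega)x|^{-2}$.

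\subsection{Attracting graphs and critical graphs}

\begin{definition}
A continuous map $\varphi:\T\to\P$ is an \emph{invariant graph} of $A$ if $f_\omega(\varphi(\omega))=\varphi(S\omega)$ for all $\omega$. Its \emph{normal exponent} with respect to $\nu\in\cP(S)$ is
\[
\lambda_\nu(\varphi):=\int\log f_\omega'(\varphi(\omega))\,d\nu(\omega).
\]
We call $\varphi$ an \emph{attracting graph} if $\lambda_\mu(\varphi)<0$.
\end{definition}

The following facts are standard, see \cite[Chapters 3--5]{V1}.

\begin{proposition}\label{prop:Oseledets}
Let $A\in\cC^0$ with $L(A)>0$. For $\hat\mu$-a.e.\ $\hat\omega$ there are Oseledets lines $E^u(\hat\omega)\neq E^s(\hat\omega)$ with exponents $L(A)$ and $-L(A)$, and $E^s(\hat\omega)=:\varphi_c(\omega_0)$ depends only on $\omega_0$. Every probability measure over $\hat\mu$ that is invariant under the lifted skew product is a convex combination of the lifts of $\hat\mu$ to the graphs of $E^u$ and $E^s$.
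\end{proposition}

If $\varphi$ is an attracting graph, then $\lambda_\mu(\varphi)=-2L(A)$ and $E^u(\hat\omega)=\varphi(\omega_0)$ a.e., so there is at most one such graph. In almost every fibre it attracts all points except $\varphi_c(\omega)$. Following \cite{Keller}, we call $\varphi_c$ the \emph{critical graph}. The lifts of $\mu$ to the two graphs are denoted by $\mu_\varphi$ and $\mu_{\varphi_c}$. The next proposition is proved in Section~\ref{subsec:regular}.

\begin{proposition}\label{prop:regular}
Let $r>0$, $A\in\cC^r$ and $L(A)>0$. If $E^u(\hat\omega)$ is a.e.\ a function of $\omega_0$, then this function agrees a.e.\ with an attracting graph of class $C^r$. In particular, every attracting graph of a cocycle in $\cC^r$ is $C^r$.
\end{proposition}

\section{The critical regularity of a cocycle}

\begin{hypothesis}\label{hyp:A}
$r\in[0,\infty)$ and $A\in\cC^r$. If $r=0$, then $A$ is also H\"older continuous with some positive exponent.
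\end{hypothesis}

\begin{definition}
If $A$ has an attracting graph $\varphi$, its \emph{critical regularity} is
\begin{equation}\label{eq:rstar}
r_*(A):=\min\left\{\frac{-\lambda_\mu(\varphi)}{\chi_\mu},\ \max_{\nu\in\cP(S)}\frac{\lambda_\nu(\varphi)}{\chi_\nu}\right\}.
\end{equation}
\end{definition}

The first ratio equals $2L(A)/\chi_\mu$. It controls the smoothness of $\varphi_c$ on sets of large measure. The second ratio controls how close $\varphi_c$ can stay to $\varphi$ over most of a short interval, in terms of the length of that interval.

\begin{remark}
Both ratios have counterparts in \cite{Keller}. The first, multiplied by the positive zero of a pressure function, is the stability index in \cite[Theorem 2]{Keller}. Positivity of the second is the condition for intermingled basins in \cite[Hypothesis 2]{Keller}. The results of that paper assume negative Schwarzian derivative and do not apply to projective maps, so we prove the estimates we need.
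\end{remark}

\subsection{Discontinuity}

\begin{theorem}\label{theo:discont}
Assume Hypotheses~\ref{hyp:base} and~\ref{hyp:A}. If $A$ has an attracting graph and $r\le r_*(A)$, then there are $B_k\in\cC^r$ such that
\[
B_k\to A\ \text{ in }\cC^r\qquad\text{and}\qquad \lim_{k\to\infty}L(B_k)=0<L(A).
\]
\end{theorem}

\begin{example}\label{ex}
Let $S\omega=2\omega$, let $\mu$ be Lebesgue measure, and for $s,t>0$ let
\[
A(\omega)=\diag\big(e^{u(\omega)},e^{-u(\omega)}\big),\qquad u(\omega)=t-(t+s)\cos(2\pi\omega).
\]
The horizontal line is an attracting graph with $\log f_\omega'(\varphi(\omega))=-2u(\omega)$. This function has mean $-2t$ and takes its maximum $2s$ at the fixed point $0$. Hence $L(A)=t$ and $r_*(A)=2\min\{s,t\}/\log2$, which can be any positive number.
\end{example}

\begin{corollary}
The single holonomy conjecture is false. It remains false if all holonomies are the identity and the cocycles converge in Lipschitz norm.
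\end{corollary}

\begin{proof}
Take $A$ from Example~\ref{ex} with $r_*(A)\ge1$, and $B_k$ from Theorem~\ref{theo:discont} with $r=1$. Equip $\{0,1\}^\Z$ with the uniform Bernoulli measure and the metric $2^{-\min\{|j|:\,z_j\neq z_j'\}}$. Compose the cocycles with the Lipschitz factor map $z\mapsto\sum_{j\ge0}z_j2^{-j-1}$. The exponents do not change. The new cocycles are constant on local stable sets, so the identity is a stable holonomy for each of them.
\end{proof}

\begin{remark}
Lowering the exponent by exchanging the Oseledets directions is the method of \cite{Knill,Bochi}, and \cite{BV,Butler} do this with shears on long cylinders. Wang and You \cite{WY} match stable and unstable directions by smooth perturbations over rotations. The difficulty over an expanding map is that a shear cannot depend on whether another shear was applied earlier. We therefore perform the decisive step with a single shear, which sends the attractor onto the critical graph.
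\end{remark}

\subsection{Continuity}

\begin{theorem}\label{theo:nograph}
Assume Hypotheses~\ref{hyp:base} and~\ref{hyp:A}. If $A$ has no attracting graph, then $L:\cC^0\to\R$ is continuous at $A$.
\end{theorem}

\begin{theorem}\label{theo:cont}
Assume Hypotheses~\ref{hyp:base} and~\ref{hyp:A}. If $A$ has an attracting graph and $r>r_*(A)$, then $L:\cC^r\to\R$ is continuous at $A$.
\end{theorem}

The inequality $r_*(A)<0$ says that $\varphi$ attracts uniformly. In that case $A$ is uniformly hyperbolic, and uniformly hyperbolic cocycles are $C^0$-continuity points \cite{V1}. This is the case $r=0$ of Theorem~\ref{theo:cont}. Together, the three theorems give a complete classification.

\begin{corollary}
Assume Hypothesis~\ref{hyp:base}.
\begin{enumerate}[a)]
\item For $r>0$, the function $L:\cC^r\to\R$ is discontinuous at $A$ if and only if $A$ has an attracting graph and $r\le r_*(A)$.
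\item The function $L:\cC^0\to\R$ is discontinuous at a H\"older cocycle $A$ if and only if $A$ has an attracting graph and is not uniformly hyperbolic.
\end{enumerate}
At all these discontinuity points the lower limit of $L$ is zero.
\end{corollary}

\begin{remark}
Theorem~\ref{theo:nograph} follows the stationary measure argument of Furstenberg and Kifer \cite{FK} and is close to the continuity result of \cite{VY}. Proposition~\ref{prop:regular} lets us dispense with any bunching condition. For constant $S'$ and $2L(A)/\chi_\mu<r\le1$, Theorem~\ref{theo:cont} follows from \cite{FM}, and Example~\ref{ex} with $s\ge t$ shows that the threshold found there is optimal. Our proof uses stopping times in place of the energy method of \cite{BBB,FM}. It covers $r>1$ and nonlinear $S$. Through the second ratio in \eqref{eq:rstar} it also covers cocycles that are not uniformly hyperbolic and have arbitrarily large exponent.
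\end{remark}

\section{Proofs}

\subsection{Distortion estimates}

Let $\I=[0,1]$, and let $h_0,h_1,\dots:\I\to\I$ be the finitely many inverse branches of $S$, ordered from left to right. For a word $w=w_1\dots w_n$ put $|w|:=n$, $h_w:=h_{w_1}\circ\dots\circ h_{w_n}$ and $I_w:=h_w(\I)$. We regard functions on $\T$ also as functions on $\I$. The constant $D\ge1$ depends only on $S$, $\mu$ and $r$. Constants $C$ may depend on other fixed data, but not on words or running indices.

We use the following properties of $\mu$, see \cite{Bowen,PP}. It has full support and no atoms. There is a H\"older function $g:\T\to(0,1)$ with $\sum_{S\omega'=\omega}g(\omega')=1$ such that $\mu$ is the only stationary measure of the Markov chain that jumps from $\omega$ to $\omega'\in S^{-1}\omega$ with probability $g(\omega')$. With $g_w:=\prod_{j<|w|}g\circ S^j\circ h_w$,
\begin{equation}\label{eq:Gibbs}
\int_{I_w}\psi\,d\mu=\int g_w\cdot\psi\circ h_w\,d\mu,\qquad D^{-1}\le \frac{g_w}{\mu(I_w)}\le D,
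\end{equation}
and the functions $g_w/\mu(I_w)$ are equicontinuous on $\I$. Uniformly in $w$ and in the Borel set $Y$,
\begin{equation}\label{eq:mixing}
\mu\big(I_w\cap S^{-|w|-j}Y\big)=(1+o(1))\,\mu(I_w)\,\mu(Y)\qquad(j\to\infty).
\end{equation}

Let $r>0$, and write $r=r_0+\alpha$ with an integer $r_0\ge0$ and $\alpha\in(0,1]$. Let $[\psi]_r$ be the $\alpha$-H\"older constant of $\psi^{(r_0)}$. For vector valued functions put $\|\psi\|_r:=\|\psi\|_\infty+[\psi]_r$. For scalar and matrix valued functions, let $\|\cdot\|_r$ be the norm of the associated multiplication operator. This is an equivalent norm. It is submultiplicative, dominates $\|\cdot\|_\infty+[\,\cdot\,]_r$, and is the usual norm on constants.

The rescaled branches $(h_w-h_w(0))/|I_w|$ and their inverses are bounded in every $C^j$-norm, uniformly in $w$. Therefore
\begin{equation}\label{eq:scale}
D^{-1}\|\psi\circ h_w\|_r\le\sup_{I_w}|\psi|+|I_w|^r\,[\psi|_{I_w}]_r\le D\,\|\psi\circ h_w\|_r ,
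\end{equation}
and in particular
\begin{equation}\label{eq:flat}
\|\psi\circ h_w-\psi(\omega)\|_r\le C\,\|\psi\|_r\,|I_w|^{\min\{r,1\}}\qquad(\omega\in I_w).
\end{equation}
Let $q\in C^r(\T)$ be positive and $q_n:=\prod_{j<n}q\circ S^j$. Summing \eqref{eq:flat} over the suffixes of a word $w$ of length $n$ gives, for $\omega\in I_w$,
\begin{equation}\label{eq:dist}
\|\log q_n\circ h_w-\log q_n(\omega)\|_r\le C,\qquad\|(q_n\circ h_w)^{\pm1}\|_r\le C\,q_n(\omega)^{\pm1}.
\end{equation}
This applies to $q=S'$, and $|I_w|$ is comparable to $1/(S^n)'(\omega)$.

\begin{lemma}\label{lem:glue}
Let $\psi\in C^r(\T)$. If $\|\psi\circ h_w\|_r\le M|I_w|^r$ for all words $w$ of some fixed length, then $\|\psi\|_r\le CM$ on $\T$.
\end{lemma}

\begin{proof}
By \eqref{eq:scale} and interpolation, on each $I_w$ we have $|\psi|\le CM$ and $|\psi^{(r_0)}|\le CM|I_w|^\alpha$, and $\psi^{(r_0)}$ has H\"older constant at most $CM$. An arc of length $t$ splits into at most two pieces lying in single intervals $I_w$ and, possibly, an arc made of whole intervals $I_w$. At the endpoints of the latter, $|\psi^{(r_0)}|\le CMt^\alpha$.
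\end{proof}

The next lemma is an elementary form of the estimate used in \cite[Section 3]{Keller} to bound the distance between the attractor and the critical graph from below.

\begin{lemma}\label{lem:shadow}
Let $f_j:[-2\delta,2\delta]\to\R$ satisfy $|f_j'|\le l_j$ for $j\ge1$, and let $M:=\sup_{n\ge0}l_1\cdots l_n$. Suppose that $M|x|\le\delta'\le\delta$ and that the orbit of $0$ under $f_1,f_2,\dots$ lies in $[-\delta,\delta]$ at times $0,\dots,n-1$. Then the orbits of $0$ and $x$ are at most $\delta'$ apart at times $0,\dots,n$.
\end{lemma}

\begin{proof}
By induction, their distance at time $j\le n$ is at most $l_1\cdots l_j|x|$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:regular}, and a normal form}\label{subsec:regular}

Describe $\hat\omega$ by $\omega_0$ and its past, that is, by the words $w(j)$ of length $j$ with $\omega_{-j}=h_{w(j)}(\omega_0)$. By \eqref{eq:Gibbs}, $\hat\mu$ is equivalent to the product of its marginal on pasts with $\mu$. Let $E^u(\hat\omega)=\varphi(\omega_0)$ a.e. Fix a typical $\hat\omega$. By Fubini's theorem, its past combined with $\mu$-a.e.\ $\omega\in\I$ gives an Oseledets regular point with unstable line $\varphi(\omega)$.

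Put $L:=L(A)$. The Oseledets--Pesin reduction \cite[Supplement]{KH} gives matrices $C_j$ with $\log\|C_j^{\pm1}\|=o(j)$ and
\[
C_{j-1}^{-1}A(\omega_{-j})C_j=\diag(a_j,a_j'),\qquad |a_j|\ge e^{L/2},\quad|a_j'|\le e^{-L/2}.
\]
By \eqref{eq:flat}, $C_{j-1}^{-1}(A\circ h_{w(j)})C_j=(\mathrm{Id}+E_j)\diag(a_j,a_j')$ with $\|E_j\|_r\to0$. On slopes $\gamma\in C^r(\I)$ this matrix function acts by
\[
\gamma\mapsto\frac{E_j^{21}+(1+E_j^{22})\,\theta_j\gamma}{1+E_j^{11}+E_j^{12}\,\theta_j\gamma},\qquad\theta_j:=a_j'/a_j,\quad|\theta_j|\le e^{-L}.
\]
For $j$ larger than some $j_0$, these maps are uniform contractions of the closed unit ball of the Banach algebra $C^r(\I)$. So there are $\gamma_j$, $j\ge j_0$, in this ball such that $\gamma_{j+1}$ is mapped to $\gamma_j$. Let $\Gamma(\omega)$ be the line spanned by
\[
A^{j_0}(h_{w(j_0)}\omega)\,C_{j_0}\,(1,\gamma_{j_0}(\omega))^\top .
\]
Then $\Gamma$ is $C^r$ on $\I$. Vectors in $\Gamma(\omega)$ shrink exponentially along the chosen past, because for large $j$ each forward step multiplies the first coordinate by at least $e^{L/4}$ in modulus. Hence $\Gamma=\varphi$ a.e.

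The identities $\Gamma=(A\Gamma)\circ h_i$ hold a.e., and so everywhere on $\I$. The point $h_0(1)=h_1(0)$ is a preimage of $0\in\T$ in the interior of $\I$. Using the identities near this point, we see that $\Gamma$ is well defined and $C^r$ on $\T$. It is invariant, and $\lambda_\mu(\Gamma)=-2L$.\qed

\medskip

Suppose now that $A$ satisfies Hypothesis~\ref{hyp:A} and has an attracting graph $\varphi$. Conjugate by the rotations that take the horizontal line to $\varphi(\omega)$. They are defined up to sign, and we fix the sign of the conjugated cocycle by making its upper left entry positive. On a neighbourhood of $A$ this is a homeomorphism in the $C^r$-topology that preserves $L$. So we may assume
\begin{equation}\label{eq:normal}
A=\begin{pmatrix}a&-ac\\0&a^{-1}\end{pmatrix},\qquad a>0,\qquad q:=a^{-2},\qquad\lambda_\nu(\varphi)=\int\log q\,d\nu .
\end{equation}
We give the line through $(\xi,1)^\top$ the coordinates $\xi$ and $\gamma=1/\xi$, so that $\varphi$ is $\{\gamma=0\}$. Put $c_n:=\sum_{j<n}q_j\cdot c\circ S^j$. Then $(A^n)^{-1}$ acts by $\xi\mapsto q_n\xi+c_n$, and $A^n$ acts by $\gamma\mapsto q_n\gamma/(1-c_n\gamma)$. In the coordinate $\xi$, almost everywhere,
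\begin{equation}\label{eq:phic}
\varphi_c=\sum_{j\ge0}q_j\cdot c\circ S^j=q_n\cdot\varphi_c\circ S^n+c_n .
\end{equation}

\subsection{Proof of Theorem~\ref{theo:discont}}

The cocycles at which $L$ has lower limit zero form a closed subset of $\cC^r$. We may therefore make arbitrarily small preliminary changes to $q$ and $c$ in \eqref{eq:normal}.

Choose $\nu$ with $\lambda_\nu(\varphi)\ge r\chi_\nu$. Then $\nu\neq\mu$, so there is a smooth $u$ with $\int u\,d\mu<0<\int u\,d\nu$. Replacing $q$ by $qe^{tu}$ with small $t>0$, we obtain
\begin{equation}\label{eq:strict}
\int(\log q+r\log S')\,d\mu<0<\int(\log q-r\log S')\,d\nu .
\end{equation}
These inequalities persist when $r$ is increased slightly, so by Hypothesis~\ref{hyp:A} we may assume $r>0$. Periodic orbit measures are dense in $\cP(S)$, so we may also assume that $\nu$ is carried by a periodic orbit.

Let the word $p$ be the itinerary of a point of this orbit over one minimal period. It is not a power of a shorter word. Pick a word $p'\neq p$ of the same length and put
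\[
u_n:=p^np',\qquad\ell_n:=|u_n|,\qquad Z_n:=I_{u_n},\qquad\pi_n:=\mu(Z_n),\qquad Q_n:=q_{\ell_n}\circ h_{u_n}.
\]
The numbers $\pi_n$ decay exponentially. By \eqref{eq:dist} and the second inequality in \eqref{eq:strict},
\begin{equation}\label{eq:close}
\|1/Q_n\|_r=o(|Z_n|^r).
\end{equation}
By \eqref{eq:phic},
\begin{equation}\label{eq:phic-on-Z}
\varphi_c\circ h_{u_n}=Q_n\cdot(\varphi_c+\sigma_n),\qquad\sigma_n:=\sum_v(c/q_{|v|})\circ h_v ,
\end{equation}
where $v$ runs over the non-empty suffixes of $u_n$. The $C^r$-norms of the summands decay exponentially in $|v|$, and $u_n$ is a suffix of $u_{n+1}$. So $\sigma_n$ converges in $C^r(\I)$ to some $\sigma$.

Adding a constant $t$ to $c$ changes $\varphi_c+\sigma$ by $t$ times an a.e.\ finite, strictly positive function. The zero sets for different $t$ are thus disjoint, and after one more small change we may assume
\begin{equation}\label{eq:nonzero}
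\varphi_c+\sigma\neq0\quad\mu\text{-a.e.}
\end{equation}
By \eqref{eq:close}--\eqref{eq:nonzero}, the critical graph is within $o(|Z_n|^r)$ of the attractor over most of $Z_n$.

Next we show that $\varphi_c$ agrees with a $C^r$-function on a large set. Results of this kind go back to Stark \cite{Stark}. By the first inequality in \eqref{eq:strict} there is $\delta>0$ such that
\[
\Theta_j:=\log q_j+r\log(S^j)'+j\delta\to-\infty\quad\mu\text{-a.e.}
\]
Fix a smooth function $\vartheta$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For $K\ge0$ define
\[
T_{j,K}\psi:=\vartheta(\Theta_j-K)\cdot q_j\cdot\psi\circ S^j .
\]

\begin{lemma}\label{lem:cutoff}
The operator $T_{j,K}$ has norm at most $Ce^{K-j\delta}$ on $C^r(\T)$. Consequently, for each $\epsilon>0$ there is $\tilde\varphi_c\in C^r(\T)$ with $\mu\{\tilde\varphi_c=\varphi_c\}>1-\epsilon$.
\end{lemma}

\begin{proof}
Let $|w|=j$. If $T_{j,K}\psi$ does not vanish on $I_w$, then $\Theta_j(\omega)\le K+1$ for some $\omega\in I_w$, and so $q_j(\omega)\le Ce^{K-j\delta}|I_w|^r$. By \eqref{eq:dist}, the function $\vartheta(\Theta_j\circ h_w-K)$ has bounded $C^r$-norm, and
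\[
\|(T_{j,K}\psi)\circ h_w\|_r\le Ce^{K-j\delta}|I_w|^r\|\psi\|_r .
\]
Lemma~\ref{lem:glue} gives the first claim. Hence $\tilde\varphi_c:=\sum_jT_{j,K}c$ is $C^r$. It equals $\varphi_c$ on $\{\sup_j\Theta_j\le K\}$, and the measure of this set tends to $1$ as $K\to\infty$.
\end{proof}

Call $j\ge0$ a \emph{visit} of $\omega$ if $S^j\omega\in Z_n$. Let $N_j(\omega)$ be the number of visits in $[0,j]$, and put $s_j:=(-1)^{N_j}$. The following lemma is the usual Poisson approximation for visits to a long cylinder.

\begin{lemma}\label{lem:Poisson}
For all $j_1<\dots<j_k$ we have $\mu(\bigcap_iS^{-j_i}Z_n)\le(C\pi_n)^k$. If $R>0$ and $N:=\lfloor R/\pi_n\rfloor$, then
\[
\limsup_{n\to\infty}\int\Big(\frac1N\sum_{j<N}s_j\Big)^2d\mu\le\frac1R .
\]
\end{lemma}

\begin{proof}
Suppose two visits are $j$ steps apart with $1\le j\le(n-1)|p|$. Then $p$ occurs in $p^n$ at offset $j$. Since $p$ is not a power of a shorter word, $|p|$ divides $j$. But then the block $p'$ of the first occurrence of $u_n$ coincides with a block $p$ of the second, which is impossible. For $j>(n-1)|p|$, \eqref{eq:Gibbs} gives
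\[
\mu(Z_n\cap S^{-j}Y)\le D\mu(I_{p^{n-1}})\mu(Y)\le C\pi_n\mu(Y).
\]
The first claim follows by induction.

If all gaps $j_{i+1}-j_i$ exceed $2\ell_n$, the measure of the intersection is $(1+o(1))\pi_n^k$ by \eqref{eq:mixing}. Moreover $\ell_n\pi_n\to0$. So if $(j-i)\pi_n\to t>0$, dominated convergence yields
\[
\int s_is_j\,d\mu=\sum_{k\ge0}(-2)^k\sum_{i<j_1<\dots<j_k\le j}\mu\Big(\bigcap_lS^{-j_l}Z_n\Big)\to\sum_{k\ge0}\frac{(-2t)^k}{k!}=e^{-2t}.
\]
Hence the integral in the lemma tends to $\int_0^1\!\int_0^1e^{-2R|t-t'|}\,dt\,dt'\le1/R$.
\end{proof}

\paragraph{The perturbation.}
Fix $R>0$ and $\epsilon>0$. By Lemma~\ref{lem:cutoff} and \eqref{eq:nonzero}, there are $\tilde\varphi_c\in C^r(\T)$ and a compact set $G\subset(0,1)$ with $\mu(G)>1-\epsilon$ on which $\varphi_c=\tilde\varphi_c\neq-\sigma$. Let $\beta$ be smooth, equal to $1$ on $G$, and compactly supported in $(0,1)\cap\{\tilde\varphi_c+\sigma\neq0\}$. For large $n$ define $\kappa_n,\tilde\kappa_n\in C^r(\T)$ to be zero outside $h_{u_n}(\operatorname{supp}\beta)$ and otherwise by
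\[
\kappa_n\circ h_{u_n}=\frac{\beta}{Q_n\cdot(\tilde\varphi_c+\sigma_n)},\qquad\tilde\kappa_n\circ h_{u_n}=\beta\cdot Q_n\cdot(\tilde\varphi_c+\sigma_n).
\]
The functions $\beta/(\tilde\varphi_c+\sigma_n)$ are bounded in $C^r$. So \eqref{eq:close} and Lemma~\ref{lem:glue} give $\|\kappa_n\|_r\to0$. The same lemma gives $\|\tilde\kappa_n\|_r\le e^{Cn}$. Let $m$ be a sufficiently large fixed multiple of $n$. By Lemma~\ref{lem:cutoff},
\[
\rho_n:=-2\,T_{m,0}\tilde\kappa_n
\]
then tends to $0$ in $C^r$. Write $U(t):=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and define
\[
B_n:=A\cdot U(\kappa_n)^\top\cdot U(\rho_n).
\]
Then $B_n\to A$ in $\cC^r$. Along an orbit, $\kappa_n$ vanishes except at visits, and $\rho_n$ vanishes except $m$ steps before visits.

\paragraph{The exponent of $B_n$.}
Let $N=\lfloor R/\pi_n\rfloor$. Call $\omega$ \emph{good} if each of its visits $j<N+m$ satisfies:
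\begin{enumerate}[(i)]
\item $m\le j<N$, and there is no visit in $(j,j+m]$;
\item $S^{j+\ell_n}\omega\in G$;
\item $\Theta_m(S^{j-m}\omega)\le0$.
\end{enumerate}
By Lemma~\ref{lem:Poisson}, condition (i) fails on a set of measure at most $2m\pi_n+C(N+m)m\pi_n^2=o(1)$. By \eqref{eq:Gibbs}, condition (ii) fails on a set of measure at most $(N+m)\pi_nD\epsilon$. By \eqref{eq:dist} and \eqref{eq:Gibbs}, condition (iii) fails at some visit in $[m,N)$ on a set of measure at most $N\pi_nD\,\mu\{\Theta_m>-C\}=o(1)$. So the good set has measure at least $1-DR\epsilon-o(1)$.

Conjugate by the measurable matrix function $P:=U(\varphi_c)$. This turns $A$ into $\Delta:=\diag(a,a^{-1})$ and $B_n$ into $\Delta\cdot P^{-1}U(\kappa_n)^\top P\cdot U(\rho_n)$. Let $j<N$ be a visit of a good point $\omega$, and put $\xi:=\varphi_c(S^j\omega)$. By (ii), (iii) and \eqref{eq:phic-on-Z},
\[
\kappa_n(S^j\omega)=1/\xi,\qquad\rho_n(S^{j-m}\omega)=-2\xi\,q_m(S^{j-m}\omega),\qquad\big|\log|\xi|\big|\le Cn .
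\]
Direct multiplication gives
\[
U(-\xi)\,U(1/\xi)^\top\,U(\xi)=\begin{pmatrix}0&-\xi\\1/\xi&0\end{pmatrix}U(2\xi),\qquad U(2\xi)\,\Delta^m\,U(-2\xi q_m)=\Delta^m,
\]
where $\Delta^m$ and $q_m$ are evaluated at $S^{j-m}\omega$. By (i), the time intervals $[j-m,j]$ of different visits are disjoint and lie in $[0,N)$. So the conjugate of $B_n^N(\omega)$ is the product of the diagonal matrices $\Delta(S^j\omega)$, with one antidiagonal matrix inserted at each visit. Therefore, for good $\omega$,
\begin{equation}\label{eq:alternating}
\log\|B_n^N(\omega)\|\le\Big|\sum_{j<N}s_j(\omega)\log a(S^j\omega)\Big|+Cn\,N_N(\omega)+\log\|P(\omega)\|+\log\|P(S^N\omega)\| .
\end{equation}

Since $\int N_N\,d\mu\le R+1$ and $n/N\to0$, the last three terms are $o(N)$ in measure. The signs $s_j$ change at most $N_N$ times, and $\int\log a\,d\mu=L(A)$. So by the ergodic theorem
\[
\Big|\sum_{j<N}s_j\cdot(\log a\circ S^j-L(A))\Big|\le2(N_N+1)\max_{i\le N}\Big|\sum_{j<i}(\log a\circ S^j-L(A))\Big|
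\]
is $o(N)$ in measure as well. Finally, $N^{-1}\log\|B_n^N\|\le\log\|A\|_\infty+o(1)$ everywhere. Hence \eqref{eq:alternating} and Lemma~\ref{lem:Poisson} give
\[
\limsup_{n\to\infty}L(B_n)\le\limsup_{n\to\infty}\frac1N\int\log\|B_n^N\|\,d\mu\le\frac{L(A)}{\sqrt R}+DR\epsilon\,\log\|A\|_\infty .
\]
The right side becomes arbitrarily small if we choose first $R$ large and then $\epsilon$ small.\qed

\subsection{Proof of Theorem~\ref{theo:nograph}}

As $L$ is upper semicontinuous, at a discontinuity point $A$ there is a sequence $B_k\to A$ with
\begin{equation}\label{eq:defect}
L(B_k)\to(1-2b)\,L(A),\qquad L(A)>0,\quad b\in(0,\tfrac12].
\end{equation}
So the theorem follows from the next lemma.

\begin{lemma}\label{lem:defect}
Let $A$ be H\"older continuous, let $B_k\to A$ uniformly, and assume \eqref{eq:defect}. Then $A$ has an attracting graph $\varphi$. Along a subsequence there are $F_{B_k}$-invariant probabilities $\eta_k$ over $\mu$ such that
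\begin{enumerate}[a)]
\item $\int_{I_w\times\P}\psi\circ F_{B_k}^{|w|}\,d\eta_k=\int g_w\,\psi\,d\eta_k$ for all words $w$ and bounded measurable $\psi$;
\item $\frac1n\log|B_k^n(\omega)x|\to-L(B_k)$ for $\eta_k$-a.e.\ $(\omega,x)$;
\item $\eta_k\to b\,\mu_\varphi+(1-b)\,\mu_{\varphi_c}$ weakly.
\end{enumerate}
\end{lemma}

\begin{proof}
For $B\in\cC^0$ consider the Markov operator
\[
P_B\psi(\omega,x):=\sum_{S\omega'=\omega}g(\omega')\,\psi(\omega',B(\omega')^{-1}x).
\]
It preserves $C(\T\times\P)$, so it has stationary probabilities, and these project to $\mu$. We have $P_B(\psi\circ F_B)=\psi$, and $P_B^{|w|}(1_{I_w}\cdot\psi\circ F_B^{|w|})=g_w\psi$ for $\omega\neq0$. So each stationary probability is $F_B$-invariant and satisfies a) for $B$.

If $L(B_k)>0$, let $\eta_k$ be the lift of $\mu$ to the stable Oseledets line of $B_k$, which is stationary. If $L(B_k)=0$, take any stationary probability. In both cases b) holds.

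Pass to a weak limit $\eta$. It is $P_A$-stationary. By a) for words of length one, its fibre measures satisfy $A(\omega)_*\eta_\omega=\eta_{S\omega}$ a.e. Hence the family $\hat\omega\mapsto\eta_{\omega_0}$ defines an invariant measure over $\hat\mu$. We also have $\int\log|A(\omega)x|\,d\eta=(2b-1)L(A)$. Proposition~\ref{prop:Oseledets} now gives
\[
\eta_{\omega_0}=b\,\delta_{E^u(\hat\omega)}+(1-b)\,\delta_{\varphi_c(\omega_0)}\quad\hat\mu\text{-a.e.}
\]
Since $b>0$, the line $E^u(\hat\omega)$ is a function of $\omega_0$. Proposition~\ref{prop:regular} provides $\varphi$, and c) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:cont}}

The case $r=0$ was settled in Section~2. Let $r>0$, let $A$ have the form \eqref{eq:normal}, and put $L:=L(A)$. Suppose for a contradiction that $B_k\to A$ in $\cC^r$ and that \eqref{eq:defect} holds. There is one case for each ratio in \eqref{eq:rstar}. In both, a mass $b$ follows a reference orbit until that orbit leaves a neighbourhood of an invariant graph, and we show that there is not enough mass at the place of exit. All measures below project to the non-atomic measure $\mu$, so weak convergence on $\T\times\P$ and on $\I\times\P$ are equivalent.

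\begin{proof}[Proof of Theorem~\ref{theo:cont} when $r>\max_\nu\lambda_\nu(\varphi)/\chi_\nu$]
We work in the coordinate $\gamma$. The function $\log q-r\log S'$ has negative integral for every $\nu\in\cP(S)$, so its Birkhoff sums tend to $-\infty$ uniformly. By \eqref{eq:dist} we can fix $\ell$ with
\[
|I_w|^r\,\|q_\ell\circ h_w\|_r\le\frac1{8D}\qquad\text{for all }|w|=\ell .
\]
Put $\theta:=\min_{|w|=\ell}|I_w|^r$, and let $\delta>0$ be small. Suppose $\gamma\in C^r(\I)$ satisfies
\begin{equation}\label{eq:ball}
\|\gamma\|_r\le\delta\qquad\text{and}\qquad\|\gamma\|_\infty\le\theta\delta .
\end{equation}
Then $\|\gamma\circ h_w\|_r\le2D|I_w|^r\delta$ for $|w|=\ell$, by \eqref{eq:scale}. The map $F_A^\ell$ takes the graph of $\gamma|_{I_w}$ to the graph of $\big(q_\ell\gamma/(1-c_\ell\gamma)\big)\circ h_w$. This function has norm at most $\frac\delta4(1-C\delta)^{-1}\le\frac\delta2$. So for large $k$, the corresponding image under $F_{B_k}^\ell$ has norm at most $\delta$, for every $\gamma$ satisfying \eqref{eq:ball}.

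There is an integer $j$, independent of $\delta$, with the following property: if $\|\gamma\|_r\le\delta$ and $\|\gamma\|_\infty>\theta\delta$, then $|\gamma|>\theta\delta/2$ on some $I_v$ with $|v|=j$. Choose $\delta_0$ such that, for large $k$, the fibre map of $B_k$ over $\omega$ has derivative at most $e^Lq(\omega)$ on $[-2\delta_0,2\delta_0]$. Now fix $\delta$ so small that, for large $k$, orbits starting in $[-\delta,\delta]$ stay in $[-\delta_0,\delta_0]$ for $\ell$ steps, and such that
\begin{equation}\label{eq:delta}
D\,\mu_{\varphi_c}\{|\gamma|\le2\delta\}<\frac bD\min_{|v|=j}\mu(I_v).
\end{equation}

Let $\Gamma_w(\omega)$ be the image of the horizontal line under $B_k^{|w|}(h_w\omega)$. Among the words whose length is a multiple of $\ell$, let $W_k$ be the set of those with $\|\Gamma_w\|_\infty>\theta\delta$ that have no proper prefix of this kind. The intervals $I_w$, $w\in W_k$, have disjoint interiors. By induction, $\|\Gamma_w\|_r\le\delta$ for $w\in W_k$. Put
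\[
M(\omega):=\sup_{n\ge0}e^{nL}q_n(\omega),\qquad E:=\{(\omega,\gamma):M(\omega)|\gamma|\le\theta\delta/4\}.
\]
As $\int\log q\,d\mu=-2L$, the function $M$ is finite a.e. For each $K$ we have $\eta_k(E)\ge\eta_k\{|\gamma|<\theta\delta/(4K)\}-\mu\{M>K\}$. So Lemma~\ref{lem:defect}c) gives
\begin{equation}\label{eq:E}
\liminf_{k\to\infty}\eta_k(E)\ge b .
\end{equation}

Let $(\omega,\gamma)\in E$. If $\omega$ lies in no $I_w$ with $w\in W_k$, then by Lemma~\ref{lem:shadow} the orbit of $\gamma$ stays in $[-2\delta_0,2\delta_0]$ forever. For a.e.\ such $\omega$, the fibre derivative along this orbit decays exponentially. By Lemma~\ref{lem:defect}b), however, it has exponential rate $2L(B_k)\ge0$ for $\eta_k$-a.e.\ point. So we may assume $\omega\in I_w$ with $w\in W_k$.

By Lemma~\ref{lem:shadow}, the point $F_{B_k}^{|w|}(\omega,\gamma)$ is then within $\theta\delta/4$ of the graph of $\Gamma_w$. For some $v=v(w)$ of length $j$ it therefore belongs to the closed set
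\[
Y_v:=\{(\omega',\gamma'):|\gamma'|\le2\delta,\ \text{ and }|\gamma'|\ge\theta\delta/4\text{ if }\omega'\in\operatorname{int}I_v\}.
\]
By Lemma~\ref{lem:defect}a),
\[
\eta_k(E)\le\sum_{w\in W_k}\int_{Y_{v(w)}}g_w\,d\eta_k\le\max_{|v|=j}\ \sup_w\int_{Y_v}\frac{g_w}{\mu(I_w)}\,d\eta_k .
\]
The densities $g_w/\mu(I_w)$ form a relatively compact subset of $C(\I)$. So Lemma~\ref{lem:defect}c), \eqref{eq:Gibbs} and \eqref{eq:delta} imply
\[
\limsup_{k\to\infty}\eta_k(E)\le b\Big(1-\frac1D\min_{|v|=j}\mu(I_v)\Big)+D\,\mu_{\varphi_c}\{|\gamma|\le2\delta\}<b .
\]
This contradicts \eqref{eq:E}.
\end{proof}

In the other case, the images of a constant graph can be steep along exceptional words. We first show that most of them are equicontinuous. The proof uses Taylor approximation at small scales, as in Yomdin's theory \cite{Yomdin}. For $B\in\cC^r$ and a unit vector $e$, put $V_w(\omega):=B^{|w|}(h_w\omega)\,e$, and let $\Gamma_w(\omega)\in\P$ be the line it spans.

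\begin{lemma}\label{lem:tight}
Suppose that $r\chi_\mu>2L$. For each $\epsilon>0$ there are a neighbourhood $\cU$ of $A$ in $\cC^r$ and a compact set $\cK\subset C(\I,\P)$ such that, for all $B\in\cU$ and all $e$,
\[
\limsup_{N\to\infty}\frac1N\sum_{n<N}\ \sum_{|w|=n,\ \Gamma_w\notin\cK}\mu(I_w)\le\epsilon .
\]
\end{lemma}

\begin{proof}
It suffices to obtain the bound $C\epsilon$ with $C$ independent of $\epsilon$. For $\omega\in I_w$ with $|w|=n$ put
\[
X_n(\omega):=\log\frac{\|V_w\|_r}{|V_w(S^n\omega)|}\ge0 .
\]
Let $|u|=\ell$. Then $V_{wu}=(B^\ell\circ h_u)\cdot(V_w\circ h_u)$. A matrix in $\SL$ has the same norm as its inverse. Hence, for $\omega\in I_{wu}$,
\begin{equation}\label{eq:X}
X_{n+\ell}(\omega)\le2\log\|B^\ell\circ h_u\|_r+\log\frac{\|V_w\circ h_u\|_r}{|V_w(S^n\omega)|}.
\end{equation}
By \eqref{eq:scale} there is $C_1$ such that $2\log\|B^\ell\circ h_u\|_r\le C_1\ell$ and $X_{n+\ell}-X_n\le C_1\ell$, for all $\ell\ge1$ and all $B$ in a fixed bounded neighbourhood of $A$.

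Let $T\ge2$ and $s:=\sup_{I_u}|V_w|$. Call the pair $(w,u)$ \emph{polynomial} if $s\ge T|I_u|^r\|V_w\|_r$. In that case $V_w$ differs on $I_u$ by at most $s/T$ from its Taylor polynomial $\Pi$ of degree $r_0$. So
\[
I_u\cap\{|V_w|<s/T\}\subset I_u\cap\Big\{|\Pi|<\tfrac4T\sup_{I_u}|\Pi|\Big\}.
\]
The set on the right consists of at most $r_0+1$ intervals. By Remez's inequality, their length relative to $|I_u|$ tends to $0$ uniformly as $T\to\infty$. As $\mu$ has no atoms, we can fix $T$, independently of $\ell$, such that the preimage of this set under $h_u$ has measure at most $\epsilon$. For polynomial pairs we also have $\|V_w\circ h_u\|_r\le2Ds$. So by \eqref{eq:X} and \eqref{eq:Gibbs},
\begin{equation}\label{eq:K}
X_{n+\ell}\le K:=C_1\ell+\log(2DT)
\end{equation}
on $I_{wu}$, outside a subset of relative measure at most $D\epsilon$.

If the pair is not polynomial, then \eqref{eq:scale} and \eqref{eq:X} give, on $I_{wu}$,
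\begin{equation}\label{eq:drift}
X_{n+\ell}-X_n\le2\log\|B^\ell\circ h_u\|_r+r\log|I_u|+\log(D(T+1)).
\end{equation}
Let $u$ be the itinerary of length $\ell$ of a $\mu$-typical point $\omega$. Then $\ell^{-1}\log|I_u|\to-\chi_\mu$. Cut $A^\ell\circ h_u$ into blocks of a fixed length $\ell_0$ and apply \eqref{eq:flat} to each block. This gives
\[
\log\|A^\ell\circ h_u\|_r\le\sum_{i<\ell/\ell_0}\log\|A^{\ell_0}(S^{i\ell_0}\omega)\|+C(\ell_0).
\]
As $\mu$ is mixing and $\ell_0$ is arbitrary, $\limsup_\ell\ell^{-1}\log\|A^\ell\circ h_u\|_r\le L$. Put $\delta:=(r\chi_\mu-2L)/2$. We can now choose first $\ell$ and then $\cU$ such that, for all $B\in\cU$, the right side of \eqref{eq:drift} is at most $-\delta\ell$, except for words $u$ of total measure at most $\epsilon$.

Combining this with \eqref{eq:K}, we get $X_{n+\ell}-X_n\le-\delta\ell$ on $\{X_{n+\ell}>K\}$, outside a set of measure at most $(D+1)\epsilon$. Since
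\[
(X_{n+\ell}-K)^+-(X_n-K)^+\le(X_{n+\ell}-X_n)\,1_{\{X_{n+\ell}>K\}},
\]
it follows that
\[
\int(X_{n+\ell}-K)^+d\mu-\int(X_n-K)^+d\mu\le-\delta\ell\,\mu\{X_{n+\ell}>K\}+(\delta+C_1)\ell(D+1)\epsilon .
\]
The sum of the left sides over $n<N$ is bounded below independently of $N$. Therefore
\[
\limsup_{N\to\infty}\frac1N\sum_{n<N}\mu\{X_n>K\}\le(1+C_1/\delta)(D+1)\epsilon .
\]

Finally, there is $j$, depending only on $K$, with the following property. If $X_n(\omega)\le K$ and $\omega\in I_{wv}$ with $|w|=n$ and $|v|=j$, then $|V_w|\ge\frac12e^{-K}\|V_w\|_r$ on all of $I_v$. For such words, the functions $V_{wv}/\|V_w\|_r$ are uniformly bounded in $C^r$ and uniformly bounded away from zero. So the curves $\Gamma_{wv}$ lie in a fixed compact set $\cK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:cont} when $r>-\lambda_\mu(\varphi)/\chi_\mu$]
Choose a unit vector $e_k$ with $\frac1n\log|B_k^n(\omega)e_k|\to L(B_k)$ a.e. All but countably many directions will do. Let $m_k$ be a weak limit point, as $N\to\infty$, of
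\[
m_{k,N}:=\frac1N\sum_{n<N}(F_{B_k}^n)_*(\mu\times\delta_{\R e_k}).
\]
Then $m_k$ is $F_{B_k}$-invariant and $\int\log|B_k(\omega)x|\,dm_k=L(B_k)$. The Birkhoff averages of this integrand are a.e.\ at most $L(B_k)$, so they are a.e.\ equal to $L(B_k)$. Each weak limit point of $(m_k)$ is $F_A$-invariant and lifts to the natural extension. So Proposition~\ref{prop:Oseledets} and \eqref{eq:defect} show that
\[
m_k\to(1-b)\,\mu_\varphi+b\,\mu_{\varphi_c}.
\]

Let $m_{k,\omega}$ be the fibre measures of $m_k$. For $\psi\in C(\I\times\P)$ with $|\psi|\le1$ put
\[
\Phi_k(\omega):=\int\psi(\omega,x)\,dm_{k,\omega}(x),\qquad\Phi(\omega):=(1-b)\,\psi(\omega,\varphi(\omega))+b\,\psi(\omega,\varphi_c(\omega)).
\]
We claim that
\begin{equation}\label{eq:uniform}
\Phi_k\to\Phi\text{ in the norm of }L^\infty(\mu),\text{ and }\Phi\text{ has a continuous version on }\I .
\end{equation}
Indeed, $\Phi_k$ is a weak$^*$ limit in $L^\infty(\mu)$ of the corresponding functions for $m_{k,N}$. By \eqref{eq:Gibbs} these are
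\[
\omega\mapsto\frac1N\sum_{n<N}\sum_{|w|=n}\mu(I_w)\cdot\frac{g_w(\omega)}{\mu(I_w)}\,\psi(\omega,\Gamma_w(\omega)).
\]
Given $\epsilon$, take $\cK$ from Lemma~\ref{lem:tight}. Let $\cK'\subset C(\I)$ be the closed convex hull of $0$ and all functions $\mu(I_w)^{-1}g_w\,\psi(\cdot,\Gamma(\cdot))$ with $\Gamma\in\cK$. It is compact. For large $k$ and then large $N$, the displayed function is uniformly within $2D\epsilon$ of $\cK'$. The closed $2D\epsilon$-neighbourhood of $\cK'$ in $L^\infty(\mu)$ is weak$^*$ compact, so it contains $\Phi_k$ for all large $k$. As $\epsilon$ is arbitrary, the sequence $(\Phi_k)$ is totally bounded in norm and its limit points have continuous versions. Since $\Phi_k\to\Phi$ weak$^*$, this proves \eqref{eq:uniform}.

As $b>0$, it follows that $\varphi_c$ has a continuous version $\I\to\P$. This version satisfies $\varphi_c=(A\varphi_c)\circ h_i$ everywhere. If it met $\varphi$ at some $\omega$, it would meet $\varphi$ on the dense set of all $h_w(\omega)$, which is impossible. So $\varphi_c$ is bounded in the coordinate $\xi$.

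From now on we use the coordinate $\zeta:=\xi-\varphi_c(\omega)$. In this coordinate the inverse fibre maps of $A$ are $\zeta\mapsto q(\omega)\zeta$. For large $k$, those of $B_k$ have derivative at most $e^Lq(\omega)$ on $[-2,2]$, and they map $[-1,1]$ into $[-R,R]$, where $R:=\|q\|_\infty+1$.

Let $(\omega_n,\zeta_n)_{n\in\Z}$ be the stationary orbit of $F_{B_k}$ with marginal $m_k$, and let $\hat m_k$ be its law. Let $t_0=0,t_{-1},t_{-2},\dots$ be the backward orbit of $0$ under $B_k$ along $\omega_{-1},\omega_{-2},\dots$, and define
\[
\tau:=\inf\{n:|t_{-n}|>1\},\qquad M:=\sup_{n\ge0}e^{nL}q_n(\omega_{-n}),\qquad E:=\{M|\zeta_0|\le\tfrac12\}.
\]
The variable $M$ is a.s.\ finite and its law does not depend on $k$. As in \eqref{eq:E}, $\liminf_k\hat m_k(E)\ge b$.

By Lemma~\ref{lem:shadow}, on $E$ we have $|\zeta_{-n}-t_{-n}|\le\frac12$ for all $n\le\tau$. On $E\cap\{\tau=\infty\}$ the backward fibre derivative at $\zeta_0$ therefore decays exponentially. Its rate is a.s.\ $2L(B_k)\ge0$, so this set is null. Hence, a.s.\ on $E$, the time $\tau$ is finite and $\frac12\le|\zeta_{-\tau}|\le R+1$.

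Choose a continuous $\psi:\I\times\P\to[0,1]$ that equals $1$ on $\{\frac12\le|\zeta|\le R+1\}$ and vanishes on the graphs of $\varphi$ and $\varphi_c$. Then $\Phi=0$. The event $\{\tau=n\}$ depends only on $\omega_{-n}$, and $(\omega_{-n},\zeta_{-n})$ has law $m_k$. Therefore
\[
\hat m_k(E)\le\sum_{n\ge1}\int_{\{\tau=n\}}\psi(\omega_{-n},\zeta_{-n})\,d\hat m_k=\sum_{n\ge1}\int_{\{\tau=n\}}\Phi_k(\omega_{-n})\,d\hat m_k\le\|\Phi_k\|_{L^\infty(\mu)} .
\]
By \eqref{eq:uniform} the right side tends to $0$. This contradicts $b>0$ and completes the proof.
\end{proof}

\end{document}
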